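\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem{theorem}{Theorem}[section]
\renewcommand{\thetheorem}{\arabic{section}.\arabic{theorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cC}{\mathcal C}
\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}\newcommand{\ft}{\mathfrak t}
\newcommand{\N}{\mathrm N}\newcommand{\cyc}{\chi_{\rm cyc}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Li}{Li}

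\title[The odd part of the tame kernel]{Values at $s=-1$ of $L$-functions for random multi-quadratic extensions of number fields, and the odd part of the tame kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R42; Secondary 11R45, 11R70, 19F27}

\begin{document}
\begin{abstract}
Fix a totally real field $F$, and let $E$ run through the totally real extensions of $F$ with group $(\Z/2\Z)^m$, ordered by discriminant. The higher Stickelberger element of $E/F$ has $2^m-1$ non-trivial components. We prove that their odd parts are independent and uniformly distributed modulo every power of $2$, and that the same holds at each negative odd integer. In particular, the odd part of the order of $K_2(\cO_E)$ is equidistributed modulo every power of $2$. The proof is unconditional. It writes the Stickelberger element as a determinant over an integral group ring, and then studies the binary digits of that determinant one at a time.
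\end{abstract}
\maketitle

\section{Introduction}

Fix a totally real number field $F$, an even integer $n\ge2$, and the group $G=(\Z/2\Z)^m$ with $m\ge1$. A \emph{$G$-extension} will mean a continuous surjection $\varphi$ from the absolute Galois group $G_F$ onto $G$ whose kernel has a totally real fixed field $E$. Each character $\chi\ne1$ of $G$ gives a quadratic character $\chi\varphi$ of $G_F$ and a quadratic extension $E_\chi$ of $F$. For a finite set $S$ of primes containing the infinite and the ramified ones, put
\[
\theta^S_{E/F}(s)=\sum_\chi L^S(s,\chi^{-1}\varphi)\,e_\chi .
\]
Here $e_\chi$ is the idempotent of $\chi$, and $L^S$ has no Euler factors at $S$. We use the same notation for other abelian extensions. For a $G$-extension, the components of $\theta^S_{E/F}(1-n)$ are non-zero rational numbers. For $x\in\Q_2^\times$ we call $x^\circ=x/2^{\ord_2x}$ the \emph{odd part} of $x$.

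When $n=2$ these components measure the tame kernel. Let $w_2(E)$ be the order of $H^0(E,\Q/\Z(2))$. Let $k_2^S(E_\chi)^-$ be the order of the subgroup of $K_2(\cO^S_{E_\chi})$ on which $\Gal(E_\chi/F)$ acts by inversion.

\begin{proposition}[Wiles \cite{Wi}; Sands {\cite[1.2, 3.7, 3.9]{Sa}}]\label{known}
Up to sign and powers of $2$, every totally real field $E$ satisfies $|K_2(\cO_E)|=w_2(E)\zeta_E(-1)$. For a $G$-extension and $\chi\neq1$, the Fitting ideal of $K_2(\cO_E^S)$ has image $k_2^S(E_\chi)^-\Z e_\chi$ in $\Z e_\chi$. Up to sign and powers of $2$,
\[
k_2^S(E_\chi)^-=\frac{w_2(E_\chi)}{w_2(F)}\,L^S(-1,\chi\varphi).
\]
\end{proposition}

The Fitting ideal and the Stickelberger ideal lie in $\Z[G]$, so the components of their elements are linked by congruences modulo powers of $2$. Sands \cite{Sa} examines these links for biquadratic extensions. One may ask whether any trace of them survives when the powers of $2$ are removed, and indeed how even one of the odd parts is distributed. We answer both questions.

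\begin{theorem}[Equidistribution Theorem]\label{main}
Let $a\ge1$, and choose an odd residue $b_\chi$ modulo $2^a$ for each $\chi\ne1$. Among the $G$-extensions of $F$ with discriminant at most $Y$, the proportion satisfying
\[
L(1-n,\chi\varphi)^\circ\equiv b_\chi\pmod{2^a}\qquad\text{for all }\chi\ne1
\]
tends to $2^{-(a-1)(2^m-1)}$ as $Y\to\infty$. The same is true for $L^S(1-n,\chi\varphi)$, where $S$ consists of the infinite primes and those ramified in $E$.
\end{theorem}

Thus, for every $F$ and $m$, the odd part of $|K_2(\cO_E)|$ is $3$ modulo $4$ for exactly half of the fields $E$. This and other consequences are in Section V.

Earlier distribution theorems at the prime $2$ concern the $2$-primary part. Fouvry and Kl\"uners \cite{FK} found the distribution of $4$-ranks of class groups of quadratic fields, and Guo \cite{Gu} did so for tame kernels. Smith \cite{Sm} reached the whole $2$-primary part of class groups and Selmer groups in quadratic twist families. For odd $p$, the $p$-part of the tame kernel is the subject of the conjectures in \cite{JK}, which are largely open. The residue in Theorem \ref{main} is of a different kind, because it depends on the $p$-parts for all odd $p$ together. It becomes accessible through the theorem of Dasgupta, Kakde and Silliman \cite{DKS}, which rests on \cite{DKSW}. That theorem identifies the Stickelberger element with a determinant up to a unit of the $2$-adic \emph{group ring}. Modulo $2^k$, such a unit is a sum of terms that each involve fewer than $k$ of the ramified primes. We show that the determinant has an oscillating term involving more primes than the unit can absorb.

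The plan of varying several primes at once, so that lower-order data cancel and a Frobenius element remains, is Smith's. We carry it out with Koch's presentation \cite{Ko} and the arithmetic Milnor invariants of Morishita \cite{Mo}. Lemma \ref{cyclic} is a form of Milnor's cyclic symmetry \cite{Mi}; compare the higher R\'edei reciprocity of Koymans and Pagano \cite{KP}. The use of Cauchy--Schwarz on cylinder intersections comes from \cite{BNS}. Section III, which separates the $2^m-1$ characters from one another, is related to the moment calculations of \cite{HB} and \cite{FK}.

The method has limits. It says nothing about odd moduli or about extensions of prime conductor, and we do not determine the joint law of the $2$-adic valuations.

\section{Stickelberger Elements as Determinants}

Fix a finite set $\Sigma$ of primes of $F$, containing those above $2$ and $\infty$, such that every ideal of $\cO_F^\Sigma$ has a totally positive generator. Choose such a generator $\pi_\p$ for each $\p\notin\Sigma$. For finite $S\supset\Sigma$, let $U_S$ be the group of $S$-units modulo squares. It has dimension $|S|$ over $\FF_2$, and we identify it with the group of characters $G_F\to\FF_2$ unramified outside $S$. Residue symbols $(\beta/\p)$ and Hilbert symbols $(\alpha,\beta)_v$ take values in $\FF_2$. Since $\cO_F^S$ has class number one, $U_S$ embeds in $\bigoplus_{v\in S}F_v^\times/F_v^{\times2}$ as its own orthogonal complement.

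A homomorphism $\varphi:G_F\to G$ that kills the complex conjugations is uniquely of the form
\[
\varphi=\varphi_0+\sum_{\p\notin\Sigma}\pi_\p\otimes g_\p ,
\]
where $\varphi_0$ is such a homomorphism unramified outside $\Sigma$, and almost all $g_\p\in G$ are zero. We call $g_\p$ the \emph{type} of $\p$. The \emph{primes of $\varphi$} are those of non-zero type, and $\fd(\varphi)$ is their product. Let $\cM(X)$ be the set of $\varphi$ with $\N\fd(\varphi)\le X$. The Selberg--Delange method gives
\[
|\cM(X)|\asymp X(\log X)^{2^m-2}.
\]
Let $D_\chi$ be the totally positive square class corresponding to $\chi\varphi$. Outside $\Sigma$ it has odd order exactly at the primes in $P_\chi=\{\p:\chi(g_\p)=-1\}$.

Let $S_X$ consist of $\Sigma$ and all primes of norm at most $X$. Let $\cG$ be the Galois group of the maximal pro-$2$ extension of $F$ unramified outside $S_X$. For $\p\in S_X\setminus\Sigma$, choose a decomposition group, a generator $x_\p$ of its inertia group, and a Frobenius element $\sigma_\p$ in it. Choose elements $x_v$, indexed by $v\in\Sigma$, that fix every $\sqrt{\pi_\p}$ with $\p\in S_X\setminus\Sigma$ and are dual to a basis of $U_\Sigma$. The $x_v$ for $v\in S_X$ are minimal generators of $\cG$. Write $\cG=\cF/\cK$, with $\cF$ the free pro-$2$ group on them.

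Lift $\sigma_\p$ to $y_\p\in\cF$ and put
\[
r_\p=y_\p x_\p y_\p^{-1}x_\p^{-\N\p}.
\]
For $v\in\Sigma$, the maximal pro-$2$ quotient of $G_{F_v}$ has a minimal presentation with one relator. Fix one, lift the images of its generators to elements $y_{v,j}\in\cF$, and let $r_v$ be the relator evaluated on these lifts. Finally, fix a real prime $v_1$.

\begin{lemma}[Koch's presentation]\label{koch}
We have $\prod_{v\in S_X}r_v\in\cK^2[\cK,\cF]$, and the $r_v$ with $v\ne v_1$ generate $\cK$ as a closed normal subgroup.
\end{lemma}

\begin{proof}
The cohomology of $\cG$ with finite $2$-primary coefficients is that of $\cO_F^{S_X}$ \cite[\S10.4]{NSW}. So $H^2(\cG,\FF_2)$ is the $2$-torsion in the Brauer group of this ring. Transgression makes it dual to $\cK/\cK^2[\cK,\cF]$, and evaluation on $r_v$ is the local invariant at $v$. The invariants of a class determine it and have sum zero. This gives both statements.
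\end{proof}

Write $y=\sum_I\mu(I;y)X_I$ for the Magnus expansion of $y\in\cF$, in which $x_i=1+X_i$ and $I$ runs through words in $S_X$. Given a $2$-adic character $\rho$ of $\cG$, let $\partial y$ be the row of Fox derivatives
\begin{equation}\label{fox}
\partial_jy=\sum_I\mu(Ij;y)\prod_{i\in I}(\rho(x_i)-1),
\qquad\text{so that}\quad \rho(y)-1=\sum_j\partial_jy\cdot(\rho(x_j)-1).
\end{equation}
Let $J(y)$ be the square matrix whose row $v$ is $\partial r_v$ for $v\ne v_1$, and whose row $v_1$ is $\partial y$.

We now state the result of \cite{DKS} that we need. Let $K/F$ be an abelian CM extension with group $\Gamma$ and complex conjugation $c$. Let $S$ contain the infinite, $2$-adic and ramified primes. Let $\ft\notin S$ have residue characteristic greater than $[F:\Q]+1$. Put
\[
C=R\mathrm{Hom}_{\Z_2}(R\Gamma_c(\cO_K^S,\Z_2),\Z_2)[-3],
\]
and let $C_\ft$ be the fibre of the natural map $C\to R\Gamma(\cO_K/\ft,\Z_2(1))$. This is a perfect complex of $\Z_2[\Gamma]$-modules. Its top cohomology $H^2(C_\ft)$ is the $2$-adic completion of the Ritter--Weiss module, also called the transpose Selmer module; see \cite[\S3]{BF}, \cite[\S2]{BKS1} and \cite[\S2]{BKS2}.

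\begin{proposition}[{\cite[Theorem 1 and \S2.2]{DKS}}]\label{dks}
Over $\Z_2[\Gamma]/(1+c)$, the Fitting ideal of $H^2(C_\ft)/(1+c)$ is generated by $(1-\N\ft\,\sigma_\ft^{-1})\theta^S_{K/F}(0)$.
\end{proposition}

\begin{proposition}[The higher Stickelberger element as a determinant]\label{groupring}
Let $\mathcal E/F$ be the maximal totally real extension of exponent $2$ unramified outside $S_X$, with group $H$. Take $\rho:\cG\to\Z_2[H]^\times$ to be $\cyc^n$ times the projection to $H$. There is a unit $u\in\Z_2[H]^\times$ such that
\[
(\rho(y)-1)\,\theta^{S_X}_{\mathcal E/F}(1-n)=u\det J(y)\qquad\text{for all }y\in\cF .
\]
\end{proposition}

\begin{proof}
Take $S=S_X$ and $K=\mathcal E(\mu_{2^N})$ with $N\ge2$, and put $B=(\Z/2^N)[H]$. The ring map $\Z_2[\Gamma]\to B$ given by $\sigma\mapsto\cyc(\sigma)^{1-n}\sigma|_{\mathcal E}$ sends $c$ to $-1$. By the congruences of Deligne and Ribet \cite{DR}, it sends the generator in Proposition \ref{dks} to the reduction of
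\[
\Theta=(1-\N\ft^n\sigma_\ft)\,\theta^S_{\mathcal E/F}(1-n).
\]
Hence $\Theta$ generates the Fitting ideal of $H^2(C_\ft\otimes^{\mathbb L}B)$.

Let $M$ be $B$ with $\cG$ acting through $\rho$. Then $H^i(C\otimes^{\mathbb L}B)$ is dual to $H_c^{3-i}(\cO_F^S,M^\vee(1))$. Complex conjugations act as $-1$ on $M^\vee(1)$, so its ordinary and Tate cohomology at real primes agree in degrees $\ge0$. Artin--Verdier duality therefore identifies $H^i(C\otimes^{\mathbb L}B)$ with $H^i(\cG,M)$ for $i\le2$. It follows that $H^2(C_\ft\otimes^{\mathbb L}B)$ is the second cohomology of the fibre of $R\Gamma(\cG,M)\to R\Gamma(\cO_F/\ft,M)$.

The presentation in Lemma \ref{koch} gives a complex $M\to M^{|S|}\to M^{|S|-1}$, whose second map has rows $\partial r_v$. It computes $H^0(\cG,M)$ and $H^1(\cG,M)$, and $H^2(\cG,M)$ injects into its last cokernel. Complex conjugations act trivially on $M$, so Tate's Euler characteristic formula gives $|H^0||H^2|=|H^1|$. The injection is thus a bijection. Passing to the fibre removes the first term of the complex and adds the row $\partial y_\ft$, where $y_\ft\in\cF$ lifts a Frobenius element at $\ft$.

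So $\Theta$ and $\det J(y_\ft)$ generate the same ideal modulo $2^N$ for every $N$. They therefore differ by a unit of the local ring $\Z_2[H]$. This proves the formula for $y=y_\ft$.

Now apply any character of $H$. It does not kill $\Theta$, so the rows $\partial r_v$ with $v\ne v_1$ become independent. By \eqref{fox} they annihilate the non-zero column $(\rho(x_j)-1)_j$. Hence $\det J(y)$ is a constant multiple of $\rho(y)-1$, and the formula follows for all $y$.
\end{proof}

Let $\varphi\in\cM(X)$, suppose that $P_\chi$ is not empty, and take $\rho=\chi\varphi\cdot\cyc^n$. A direct calculation gives
\begin{equation}\label{rows}
\partial r_\p=\begin{cases}2\,\partial y_\p+(\rho(y_\p)-1)\,\partial x_\p&\text{if }\p\in P_\chi,\\
(\rho(y_\p)-\N\p)\,\partial x_\p&\text{if }\p\notin P_\chi\cup\Sigma.\end{cases}
\end{equation}
For $v\in\Sigma\setminus\{v_1\}$, the chain rule gives $\partial r_v=c_v\sum_ja_{v,j}\,\partial y_{v,j}$, where $c_v$ is a power of $2$ and the $a_{v,j}\in\Z_2$ are not all even. These numbers depend only on the restriction of $\chi\varphi$ to $G_{F_v}$.

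Order the primes of $F$ by norm, breaking ties arbitrarily. Define a square matrix $R_\chi$ over $\Z_2$, with rows and columns indexed by $\Sigma\cup P_\chi$, as follows.
\begin{itemize}
\item Row $\p\in P_\chi$ is $\frac12\partial r_\p$.
\item Row $v\in\Sigma\setminus\{v_1\}$ is $c_v^{-1}\partial r_v$.
\item Row $v_1$ is $\partial x_{\p}$, where $\p$ is the last prime of $P_\chi$.
\end{itemize}

\begin{theorem}[Determinant Formula]\label{detformula}
There is a unit $u\in\Z_2[H]^\times$, independent of $\varphi$ and $\chi$, such that
\[
L(1-n,\chi\varphi)=c_\Sigma\cdot2^{|P_\chi|}\cdot\chi\varphi(u)\cdot\prod_{\p\in P_\chi}(-\N\p)^{-1}\cdot\det R_\chi .
\]
The factor $c_\Sigma\in\Q^\times$ depends only on the restrictions of $\chi\varphi$ to the primes of $\Sigma$.
\end{theorem}

\begin{proof}
Apply $\chi\varphi$ to Proposition \ref{groupring}, taking for $y$ the generator used in row $v_1$, so that $\rho(y)-1=-2$. By \eqref{rows}, each $\p\in S_X$ outside $\Sigma\cup P_\chi$ contributes to the determinant its diagonal entry. This entry is $-\N\p$ times the Euler factor $1-\chi\varphi(\p)\N\p^{n-1}$. All Euler factors are non-zero because $n\ge2$. Cancel them, and absorb $\prod_{\p\in S_X\setminus\Sigma}(-\N\p)$ into $u$.
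\end{proof}

A bar will denote reduction modulo $2$, and $e_\p$ will denote a standard basis vector.

\begin{lemma}[The matrix modulo 2]\label{modtwo}
Put $S=\Sigma\cup P_\chi$. Let $z$ be a vector over $\FF_2$ supported on a subset $Z\subset P_\chi$ that omits the last prime.
\begin{enumerate}
\item A solution of $\bar R_\chi v=z$ corresponds to a class $\beta\in U_S$ with $\beta\ne D_\chi$, and $\beta=1$ only if $v=0$. At each $\p\in P_\chi\setminus Z$ we have $\beta=D_\chi^{v_\p}$ locally.
\item A solution of $\bar R_\chi^{\,t}w=z$ gives a class $\alpha\in U_S$ with $\alpha\ne-D_\chi$. At each $\p\in P_\chi\setminus Z$ other than the last prime, $\alpha=(-D_\chi)^{w_\p}$ locally. If $z=0$ and $w\ne0$, then $\alpha\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\beta\in U_S$ with the column $(\beta(x_j))_j$. Modulo $2$, the row $\partial y$ is then the functional $\beta\mapsto\beta(y)$. So each row of $\bar R_\chi$ comes from a non-zero functional on the square classes of one completion of $F$, and none is attached to $F_{v_1}$.

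Since $\N\p^n\equiv1\pmod4$, row $\p$ is $\beta\mapsto\beta(\sigma_\p)+D_\chi(\sigma_\p)\beta(x_\p)$. Its local kernel is $\{1,D_\chi\}$, so it is $(\,\cdot\,,-D_\chi)_\p$. Row $v_1$ is the parity of the order at the last prime, and does not vanish on $D_\chi$. This proves (1).

In (2), the equation says that a certain sum of local functionals vanishes on $U_S$. Since $U_S$ is its own orthogonal complement, these functionals are the pairings with one class $\alpha\in U_S$. This class is positive at $v_1$, so it is not $-D_\chi$. The two functionals attached to the last prime are independent, which gives the final assertion.
\end{proof}

\section{Independence of the Characters Modulo 2}

Put $\ell=\log\log X$, and let $\delta>0$ be a small constant, to be fixed in Proposition \ref{generic}. Writing $\lambda=(\log\log\N\p)/\ell$, we call $\p$
\[
\text{\emph{small} if }\lambda\le\delta,\qquad
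\text{\emph{medium} if }2\delta<\lambda\le1-2\delta,\qquad
\text{\emph{large} if }\lambda>1-\delta .
\]
Let $I_g$ be the set of medium primes of type $g$. For $\nu=1,3$, let $I_{g,\nu}$ be its subset with $\N\p\equiv\nu\pmod4$. Call $\varphi$ \emph{regular} if, for every $g\ne0$:
\begin{itemize}
\item $(\frac12-3\delta)\ell\le|I_{g,\nu}|\le\frac12\ell$ for $\nu=1,3$;
\item at most $5\delta\ell$ primes of type $g$ are not medium;
\item there is a large prime of type $g$.
\end{itemize}
The usual Tur\'an--Kubilius argument shows that all but $o(|\cM(X)|)$ members of $\cM(X)$ are regular. A regular $\varphi$ is surjective.

We need two standard analytic results.

\begin{proposition}[{Thorner--Zaman \cite{TZ}, with Stark \cite[Theorem 3]{St}}]\label{cheb}
Let $L/F$ be Galois of bounded degree, with $L\neq\Q$, group $\Gamma$ and absolute discriminant $d_L$. There is a constant $c>0$ with the following property. If $c\log x\ge\log d_L$, then the number of primes of norm at most $x$ with Frobenius class $\mathsf C$ is
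\[
\frac{|\mathsf C|}{|\Gamma|}\bigl(\Li(x)-\psi(\mathsf C)\Li(x^{\beta})\bigr)
+O\bigl(xe^{-c\log x/\log d_L}+xe^{-c\sqrt{\log x}}\bigr).
\]
The term involving $\beta$ occurs only if $\zeta_L$ has an exceptional zero $\beta$. In that case $\psi$ is a character of $\Gamma$ with $\psi^2=1$.
\end{proposition}

\begin{lemma}[Bilinear sums]\label{bilinear}
Let $\psi_\p$ be the Hecke character of $F(\sqrt{\pi_\p})/F$. There is $c>0$ such that, for all coefficients with $|a_\p|,|b_\q|\le1$ supported outside $\Sigma$,
\[
\sum_{\N\p\le Y}\sum_{\N\q\le Z}a_\p b_\q\psi_\p(\q)\ll YZ\min(Y,Z)^{-c}.
\]
\end{lemma}

\begin{proof}
Split according to the local classes of $\pi_\p$ and $\pi_\q$ at $\Sigma$. By reciprocity we may then assume $Y\le Z$. By H\"older's inequality, the $t$-th power of the sum is
\[
\ll_t Y^{t-1}\sum_{\N\mathfrak a\le Z^t}\Bigl|\sum_\p a'_\p\psi_\p(\mathfrak a)\Bigr|,\qquad |a'_\p|\le1 .
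\]
Apply Cauchy--Schwarz. Landau's bound \cite{La} for a non-trivial character modulo $\mathfrak f$ gives $\sum_{\N\mathfrak a\le x}\psi(\mathfrak a)\ll\N\mathfrak f\cdot x^{1-\vartheta}$, with $\vartheta>0$ depending only on $F$. So the sum over $\mathfrak a$ is $\ll Z^{t/2}(YZ^t+Y^4Z^{t-t\vartheta})^{1/2}$. For $t\vartheta\ge3$ this is $\ll Y^{1/2}Z^t$.
\end{proof}

Let $\cC$ be the set of pairs $c=(\chi,\pm)$ with $\chi\ne1$. Put $D_c=\pm D_\chi$ and $\cC_g=\{(\chi,\pm):\chi(g)=-1\}$. A \emph{near-solution} for $c$ is a class $\beta\in U_{\Sigma\cup P_\chi}$ that lies locally in $\{1,D_c\}$ at all but at most two medium primes of $P_\chi$. It is \emph{trivial} if it equals $1$ or $D_c$.

Call a regular $\varphi$ \emph{generic} if the following holds. For every $g\ne0$, every non-empty $\cC'\subset\cC_g$, and all non-trivial near-solutions $\beta_c$ with $c\in\cC'$, the order of $\prod_{c\in\cC'}\beta_c$ takes each parity at least three times on $I_g$.

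\begin{proposition}[Almost all extensions are generic]\label{generic}
If $\delta$ is small enough, all but $o(|\cM(X)|)$ members of $\cM(X)$ are generic.
\end{proposition}

\begin{proof}
We choose small constants in the order $\epsilon,\eta,\delta$.

\emph{Step 1: a model.} Divide the primes that are not small into bins, according to their norms modulo $4$ and to intervals of norms. Take the ratio of the endpoints of each interval between $1+\ell^{-2}$ and $(1+\ell^{-2})^2$, and include the size thresholds above among the endpoints. A \emph{box} specifies $\varphi_0$, the small primes with their types, and the type and bin of each remaining prime. A box containing a regular member of $\cM(X)$ lies in $\cM(2X)$. So it suffices to show that a random member of such a box is generic with probability $1-o(1)$.

Draw the remaining primes $\p_i$ independently from their bins, and write $\pi_i=\pi_{\p_i}$. Coincidences have negligible probability. Let $\omega_i$ record the local classes of $\pi_i$ at $\Sigma$ and at the small primes of the box. By reciprocity, $\omega_i$ determines $(\gamma/\p_i)$ for every $\gamma$ supported there, and $\omega_i,\omega_j$ determine $(\pi_j/\p_i)+(\pi_i/\p_j)$.

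Multiply any non-empty product of the signs $(-1)^{(\pi_j/\p_i)}$, $i<j$, by the indicator of given values of all the $\omega_i$. By Lemma \ref{bilinear}, applied to one pair that occurs, the expectation is $O(\exp(-c(\log X)^\delta))$. There are only $\exp(O(\ell^2))$ such expressions. With an error $o(1)$ in total variation, we may therefore treat the $(\pi_j/\p_i)$, $i<j$, as independent fair bits, independent also of the $\omega_i$. We describe square classes by their exponent vectors.

\emph{Step 2: sparse classes.} With probability $1-o(1)$ the following is true for each $g\ne0$. Let $\gamma$ be supported on $\Sigma$ and the primes of $\varphi$. Suppose that it has odd order at no more than $\epsilon\ell$ medium primes, and is a local square at all but $\epsilon\ell$ primes of $I_{g,1}$. Then $\gamma=\pm1$.

There are $\exp(O(\delta+\epsilon\log\epsilon^{-1})\ell)$ choices for $\gamma\ne\pm1$ and the exceptional set. For each choice, $\gamma$ must be a square at $\ell/3$ specified primes outside its support. If $\gamma$ involves one of the $\p_j$, this has probability at most $2^{-\ell/3}$. Otherwise $\gamma$ is fixed by the box, and the events at different primes are independent. Each has probability at most $\frac12+o(1)$, by Proposition \ref{cheb} for $F(\sqrt\gamma,\sqrt{-1})$. Indeed $\log d_L\ll\ell(\log X)^\delta$, and an exceptional zero only decreases the number of split primes. The claim follows when $\epsilon$ and $\delta$ are small.

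\emph{Step 3: labels.} Put $V=\FF_2^{\cC}$, and let $p_g$ be the projection onto the coordinates in $\cC_g$. Given near-solutions $(\beta_c)_{c\in\cC}$, label each medium prime $\p_i$ by
\[
t_i=(\ord_{\p_i}\beta_c)_c\in V.
\]
Let $T_{g,\nu}\subset p_gV$ be the set of labels that occur more than $\eta\ell$ times on $I_{g,\nu}$, and put $T_g=T_{g,1}\cup T_{g,3}$. These sets are non-empty. A prime of $I_{g,\nu}$ is \emph{rare} if its label is not in $T_{g,\nu}$. For $t\in T_g$ define
\[
L_g(t)=\operatorname{span}\{p_gp_h(t+t'):h\ne0,\ t'\in T_h\},\qquad
s_{g,\nu}=\sum_{t\in T_{g,\nu}}|L_g(t)|^{-1}.
\]
Since $L_g(t)\supset t+T_g$, we have $s_{g,\nu}\le1$. We claim that, with probability $1-o(1)$, every family of near-solutions has $s_{g,\nu}=1$ for all $g$ and $\nu$.

Fix the sets $T_{g,\nu}$, for which there are boundedly many choices. Fix also the exponents away from the medium primes. Now set aside the rare primes, the primes at which a local condition fails, and one representative prime for each label in each $T_{g,\nu}$. Fix the positions and labels of all these primes. In total there are $\exp(O(\delta+\eta\log\eta^{-1})\ell)$ choices.

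At a remaining prime $\p_i\in I_g$, the class $\beta_cD_c^{t_{i,c}}$ must be a square for each $c\in\cC_g$. If $\p_j$ is a representative of type $h$, then changing the bit $(\pi_j/\p_i)$ changes the vector of these residue symbols by $p_gp_h(t_i+t_j)$. Condition on all bits except those joining a representative to a remaining prime. The conditions at the different remaining primes are then independent, and the one at $\p_i$ has probability at most $|L_g(t_i)|^{-1}$.

Sum over the labels of the remaining primes. At least $\ell/3$ of them lie in each $I_{g,\nu}$, so the expected number of families is at most
\[
\exp\bigl(O(\delta+\eta\log\eta^{-1})\ell\bigr)\prod_{g,\nu}s_{g,\nu}^{\ell/3}.
\]
If some $s_{g,\nu}<1$, then $s_{g,\nu}\le1-|V|^{-1}$. The bound is then $o(1)$ for small $\eta$ and $\delta$, which proves the claim.

\emph{Step 4: conclusion.} Suppose that all $s_{g,\nu}=1$. Then $T_{g,1}=T_{g,3}=T_g$ is a coset of a subspace $L_g$, and
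\[
p_gp_h(T_g+T_h)\subset L_g\qquad\text{for all }g,h\ne0 .
\]
In particular $L_g$ is stable under every $p_h$. The $p_h$ separate the characters, so $L_g$ is stable under the projection $q_\chi$ onto the two coordinates $(\chi,\pm)$. The same inclusion, used in both directions, shows that $T_\chi=q_\chi T_g$ is the same for all $g$ with $\chi(g)=-1$. Therefore
\[
T_g=\prod_{\chi(g)=-1}T_\chi .
\]

Fix $\chi$. Write $\beta_\pm$ for its near-solutions and $t_\pm$ for the corresponding coordinates. Suppose that $t_\pm$ has the constant value $a$ on $T_\chi$. Then $\gamma=\beta_\pm(\pm D_\chi)^a$ has even order at all medium primes that are not rare. With at most two exceptions, it is a square at those which lie in $P_\chi$. For $\eta$ small, Step 2 gives $\gamma=\pm1$. The primes with $\nu=3$ exclude $-1$. So $\beta_\pm$ is trivial.

Suppose instead that $t_++t_-$ has the constant value $a$ on $T_\chi$. Step 2 gives $\beta_+\beta_-D_\chi^a=\pm1$ in the same way. At the primes just considered, this class is locally $(-1)^{t_-}$. So $t_-$ is constant on $T_{g,3}=T_g$ when $\chi(g)=-1$. By the previous case, both $\beta_+$ and $\beta_-$ are trivial.

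Now let $\cC'$ be as in the definition of generic, and put $\beta_c=1$ for $c\notin\cC'$. We have shown that $\sum_{c\in\cC'}t_c$ is non-constant on some factor $T_\chi$ of $T_g$. It therefore takes each value more than $\eta\ell$ times on $I_g$.
\end{proof}

Call a system $A=(A_\chi)_{\chi\ne1}$ of matrices over $\FF_2$ \emph{admissible} if it is not zero and, for each $\chi$,
\[
A_\chi=\bar R_\chi^{-1}\qquad\text{or}\qquad\bar R_\chi A_\chi=A_\chi\bar R_\chi=0 .
\]

\begin{corollary}[Existence of an odd cycle]\label{cycle}
Let $\varphi$ be generic, $A$ admissible, $k\ge2$ fixed and $X$ large. There are a type $g$, a large prime $\q_0$ of type $g$, and distinct $\q_1,\dots,\q_k\in I_g$ with the following property. If $B_{ij}$ denotes the sum over $\chi(g)=-1$ of the $(\q_i,\q_j)$ entries of $A_\chi+A_\chi^t$, then
\[
B_{01}+B_{02}+B_{12}=1\ \text{ if }k=2,\qquad
B_{01}+B_{02}+B_{1k}+B_{2k}=1\ \text{ if }k\ge3 .
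\]
\end{corollary}

\begin{proof}
Choose $g$ such that $\chi(g)=-1$ for some $\chi$ with $A_\chi\ne0$, and choose $\q_0$. Let $B$ be the matrix so defined on all primes of type $g$. If the assertion fails, then $B_{\p\p'}+B_{\p\q_0}+B_{\p'\q_0}$ has the same value for all distinct $\p,\p'\in I_g$. For each such pair put $z=e_\p+e_{\p'}$. Then $Bz$ is constant on $I_g\setminus\{\p,\p'\}$.

By Lemma \ref{modtwo}, the vectors $A_\chi z$ and $A_\chi^tz$ give near-solutions for $(\chi,+)$ and $(\chi,-)$. Trivial near-solutions have constant order on $I_g$, so genericity forces all of these to be trivial. By Lemma \ref{modtwo}(1), $A_\chi z=0$ for all these $z$ and all $\chi$ with $\chi(g)=-1$.

Thus such an $A_\chi$ is not invertible, and each of its rows is constant on $I_g$. Its rows lie in the kernel of $\bar R_\chi^{\,t}$. By Lemma \ref{modtwo}(2), a non-zero row gives a non-trivial near-solution with constant order on $I_g$. This contradicts genericity.
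\end{proof}

\section{The Higher Binary Digits}

Fix $k_0$, and let $2\le k\le k_0$. Constants may now depend on $k_0$. So far the decomposition groups and the lifts $y_\p$ have been arbitrary. We now choose them well. For a set $Q$ of medium primes, let $\cF_Q$ and $\cG_Q$ be the quotients of $\cF$ and $\cG$ obtained by killing $x_\p$ for all $\p\notin\Sigma\cup Q$.

\begin{lemma}[Choice of lifts]\label{lifts}
The choices can be made so that the following holds. Let $Q$ be any set of $2k$ medium primes. Let $\Psi:\cF_Q\to\{\pm1\}$ depend only on the $\mu(I;y)$ modulo $2$ with $|I|\le k$. Suppose that $\Psi(yz)=-\Psi(y)$ for all $y$ and some $z\in[\cF_Q,\cF_Q]$. Then, for all $x\le X$,
\[
\sum_{\q\text{ large},\ \N\q\le x}\Psi(y_\q)\ll x\exp(-c(\log X)^\delta).
\]
\end{lemma}

\begin{proof}
For each large $\q$ independently, conjugate $(x_\q,\sigma_\q)$ by a Haar-random element of $\cG$. Then choose $y_\q$ uniformly among the lifts of $\sigma_\q$. The map $\cF_Q\to\cG_Q$ is not affected, and $\cK$ maps onto its kernel. So the images of the $y_\q$ in $\cF_Q$ are independent. Each is uniform on the inverse image of the Frobenius class of $\q$.

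The expectation of $\Psi(y_\q)$ is therefore $f(\sigma_\q)$, where $f$ is a class function with $|f|\le1$ on a quotient $\Gal(L/F)$ of $\cG_Q$ of bounded order. Here $\log d_L\ll(\log X)^{1-2\delta}$. Translation by $z$ shows that $\Psi$, and hence $f$, is orthogonal to every linear character. Both main terms in Proposition \ref{cheb} therefore cancel, and the expectation of our sum satisfies the stated bound.

By Hoeffding's inequality, the sum differs from its expectation by more than $x^{3/4}$ with probability $O(e^{-c\sqrt x})$. We may assume that $\log x\ge(\log X)^{1-\delta}$. There are only $X^{O(1)}$ choices of $Q$, $\Psi$ and integral $x$, so some outcome works for all of them.
\end{proof}

List the primes of a regular $\varphi$ in order as $\p_1,\dots,\p_N$, and index the matrices $R_\chi$ by $\Sigma$ and by positions in this list. The \emph{profile of level $k$} of $\varphi$ consists of:
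\begin{itemize}
\item $\varphi_0$, $N$, the type of each $\p_i$, and whether $\p_i$ is medium, large or neither;
\item $\N\p_i$ and $(\N\p_i^{n-1}\pm1)^\circ$ modulo $2^k$;
\item the local classes of $\pi_{\p_i}$ at $\Sigma$, and the symbols $(\pi_{\p_j}/\p_i)$ for $i\ne j$;
\item $\chi\varphi(u)$ modulo $2^k$ and $R_\chi$ modulo $2^{k-1}$, for each $\chi\ne1$.
\end{itemize}
Here $u$ is the unit of Theorem \ref{detformula}. There are $\exp(O(\ell^2))$ profiles, and the profile decides whether $\varphi$ is generic. Write
\[
R_\chi=R_\chi^0+2^{k-1}Y_\chi,
\]
where $R_\chi^0$ has integer entries in $[0,2^{k-1})$. Then $\bar Y_\chi$ is the first binary digit that the profile does not record.

Fix $k+1$ positions of one type $g$. Let the primes $\q_0,\dots,\q_k$ in these positions vary, keeping $\varphi_0$, all types and all other primes fixed. We write $0,\dots,k$ for the variable primes when they occur as letters or indices. Call a function of $(\q_0,\dots,\q_k)$ \emph{simple} if it is determined by $O(\ell^2)$ functions, each of which takes boundedly many values and is independent of at least one variable. Since $k\ge2$, conditions on pairs of primes are simple. This includes the condition that the list be increasing. We write $\sim$ for equality in $\FF_2$ up to a simple function.

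For distinct $i,j\in\{0,\dots,k\}$ put
\[
S_{ij}=\sum_I\mu(Ij;y_i)\bmod2,
\]
where $I$ runs through the orderings of the other $k-1$ variable letters. Put $S_{ii}=\sum_{j\ne i}S_{ij}$, and extend the matrix $S$ by zero to all other indices.

\begin{lemma}[The top term]\label{top}
The profile of level $k$ is simple. We have $\bar Y_\chi\sim S$ if $\chi(g)=-1$, and $\bar Y_\chi\sim0$ otherwise.
\end{lemma}

\begin{proof}
If $\chi(g)=1$, neither $\chi\varphi$ nor $R_\chi$ varies. Suppose $\chi(g)=-1$. For $h\in H$, the value $\chi\varphi(h)$ is a fixed sign times $\prod_{i=0}^k(1-2\epsilon_i)$, where $\epsilon_i\in\{0,1\}$ depends only on $h$ and $\q_i$. On expanding, the term involving every variable is divisible by $2^{k+1}$. Collecting terms according to the variables they involve shows that $\chi\varphi(u)$ is simple modulo $2^k$.

Next expand the entries of $R_\chi$ by \eqref{fox} and \eqref{rows}. The values $\rho(x_v)$ for $v\in\Sigma$ do not vary, by the choice of the $x_v$, and the $a_{v,j}$ are simple. Collect the terms according to the variable letters occurring in the row index or in the word $Ij$. Each letter of $I$ contributes an even factor.

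A term involving all $k+1$ variables is therefore divisible by $2^{k-1}$. It is divisible by $2^k$ unless the row index $i$ and the letter $j$ are distinct variable letters and $I$ is an ordering of the others. These terms contribute $2^{k-1}S_{ij}$ to the entry $(i,j)$. Through $\frac12(\rho(y_i)-1)$ they contribute the same amount to the entry $(i,i)$. So $R_\chi-2^{k-1}S$ is simple modulo $2^k$. The remaining data in the profile involve at most two primes at a time.
\end{proof}

\begin{lemma}[Cyclic symmetry]\label{cyclic}
For every ordering $i_0,\dots,i_k$ of the variable letters,
\[
\mu(i_0\cdots i_{k-1};y_{i_k})\sim\mu(i_1\cdots i_k;y_{i_0}).
\]
\end{lemma}

\begin{proof}
Let $\mathfrak I$ be the augmentation ideal of $\FF_2[[\cF]]$, and let $\mathfrak r$ be the closed ideal generated by the $r_v-1$. Lemma \ref{koch} gives $\sum_v(r_v-1)\in\mathfrak I\mathfrak r+\mathfrak r\mathfrak I$. Fix once and for all an expression
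\[
\sum_v(r_v-1)=\sum_v\ \sum_{(I,I')\ne(\emptyset,\emptyset)}a(v,I,I')\,X_I(r_v-1)X_{I'} .
\]
We compare coefficients of the word $W=i_0\cdots i_k$. Every word in $r_v-1$ has length at least $2$, and every word in $r_\p-1$ contains $\p$. So only the primes of $\Sigma$ and the variable primes contribute.

A term on the right is $a(v,I,I')\mu(W';r_v)$, where $W=IW'I'$. If $v$ is variable we may assume that it occurs in $W'$. The second factor is then independent of the letters of $II'$. The first is independent of the letters of $W'$ other than $v$. Hence the right side is simple.

On the left, if $v\in\Sigma$ then $r_v-1$ is a power series without linear terms in the $y_{v,j}-1$. Its coefficient at $W$ is a polynomial in coefficients of proper subwords, so it is simple. If $i$ is variable and $W=IiI'$, the coefficient of $W$ in $r_i$ is $\mu(I;y_i)\mu(I';y_i^{-1})$. This is simple unless $I$ or $I'$ is empty. Finally, $\mu(I';y_i^{-1})+\mu(I';y_i)$ is a polynomial in the coefficients of $y_i$ at proper subwords of $I'$. The two terms that remain are those in the statement.
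\end{proof}

\begin{theorem}[Cancellation Theorem]\label{cancel}
Let $\Pi$ be a generic profile of level $k$, and let $A$ be admissible for it. Then
\[
\sum_{\substack{\varphi\in\cM(X)\\ \text{of profile }\Pi}}(-1)^{\sum_\chi\tr(A_\chi\bar Y_\chi)}\ll X\exp(-(\log X)^{\delta/2}).
\]
\end{theorem}

\begin{proof}
Choose $g$ and the variable positions by Corollary \ref{cycle}. Let $A_{ij}$ be the sum over $\chi(g)=-1$ of the $(i,j)$ entries of $A_\chi$. By Lemma \ref{top},
\[
\sum_\chi\tr(A_\chi\bar Y_\chi)\sim\sum_{i\ne j}(A_{ji}+A_{ii})S_{ij}.
\]
Use Lemma \ref{cyclic} to rotate the letter $0$ into the last place in each term. The right side becomes $\sim\Phi(y_{\q_0})$, where
\[
\Phi(y)=\sum_Wc_W\,\mu(W;y),\qquad c_W=\sum_iA_{ii}+\sum_{j\to i}A_{ji}.
\]
Here $W$ runs through the orderings of $1,\dots,k$, and $j\to i$ runs through the consecutive pairs of the cyclic word $W0$.

Let $z=[\cdots[[x_1,x_2],x_3],\dots,x_k]$. We claim that $\Phi(z)=1$. Modulo $2$, the leading term of $z-1$ is the sum of the $2^{k-1}$ words made by adding each successive letter on the left or on the right. From the second stage on, the number of words is even. So the formal sum of their first letters is always the sum of the letters $1$ and $2$, and the same holds for their last letters. At each later stage the old adjacent pairs occur twice and cancel. What remains is $B_{01}+B_{02}+B_{12}$ if $k=2$, and $B_{01}+B_{02}+B_{1k}+B_{2k}$ if $k\ge3$. This proves the claim. Since $z-1$ has no terms of degree less than $k$, we get
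\begin{equation}\label{flip}
\Phi(yz)=\Phi(y)+1 .
\end{equation}

Let $\fd_0$ be the product of the fixed primes. Restrict to $Z_i<\N\q_i\le2Z_i$ for $1\le i\le k$, and put $Z=X/(\N\fd_0\,Z_1\cdots Z_k)$. Split the sum according to the values of all the functions underlying the simple functions above. This gives $\exp(O(\ell^2))$ sums of the form
\[
T=\pm\sum_{\N(\fd_0\q_0\cdots\q_k)\le X}f_0f_1\cdots f_k\,(-1)^{\Phi(y_{\q_0})},
\]
where $f_i$ takes values in $\{0,1\}$ and is independent of $\q_i$.

Apply Cauchy--Schwarz $k$ times, doubling $\q_1,\dots,\q_k$ in turn. This removes $f_1,\dots,f_k$, and $f_0$ is constant in the sum over $\q_0$. We obtain
\[
\Bigl(\frac{|T|}{ZZ_1\cdots Z_k}\Bigr)^{2^k}\ll\frac1{ZZ_1^2\cdots Z_k^2}\sum_{\q_1,\q_1',\dots,\q_k,\q_k'}\Bigl|\sum_{\q_0}\Psi(y_{\q_0})\Bigr|.
\]
Here $\Psi$ is the product of the $2^k$ functions $(-1)^\Phi$ obtained by choosing $\q_i$ or $\q_i'$ for each $i$. The inner sum is over the large primes up to a bound which is at most $Z$.

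The terms in which two of the $2k$ primes coincide contribute $O(1/\min Z_i)$. In every other term, multiplication by the commutator $z$ formed from $\q_1,\dots,\q_k$ changes exactly one of the $2^k$ factors, by \eqref{flip}. So Lemma \ref{lifts} applies, and
\[
T\ll\frac X{\N\fd_0}\exp(-c'(\log X)^\delta).
\]
Summing over the pieces, the dyadic ranges and $\fd_0$ costs a factor $\exp(O(\ell^2))$.
\end{proof}

By Theorem \ref{detformula} the cokernel of $R_\chi$ is finite. Let $2^{\varepsilon_\chi}$ be its exponent.

\begin{proposition}[The exponent is usually bounded]\label{tight}
For fixed $e\ge2$, the proportion of $\varphi\in\cM(X)$ with $\varepsilon_\chi\ge e$ is at most $2^{2-e}+o(1)$, provided that $k_0\ge e$.
\end{proposition}

\begin{proof}
For $i\ge1$, let $V_i$ be the reduction modulo $2$ of $\{v:R_\chi v\equiv0\bmod2^i\}$. Define $W_i$ in the same way using $R_\chi^t$. The Smith normal form shows that $|V_i|=|W_i|$, and that $V_i\ne0$ exactly when $\varepsilon_\chi\ge i$. It also shows that $\langle w,v\rangle=2^{-i}w^tR_\chi v\bmod2$ is a well-defined pairing on $W_i\times V_i$ with right kernel $V_{i+1}$. Hence
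\[
|V_{i+1}|-1=1-\frac1{|V_i|}+\frac1{|V_i|}\sum_{v\ne0,\ w\ne0}(-1)^{\langle w,v\rangle}.
\]

On a profile of level $i+1$, the spaces $V_i$ and $W_i$ are fixed, and $\langle w,v\rangle$ is a constant plus $\tr(vw^t\bar Y_\chi)$. The matrix $A_\chi=vw^t$, with zero for the other characters, is admissible. By Theorem \ref{cancel}, the last term has sum $o(|\cM(X)|)$ over generic $\varphi$.

Let $m_i$ be the mean of $|V_i|-1$ over generic $\varphi$. Since $1-|V_i|^{-1}\le\min\bigl(1,\frac12(|V_i|-1)\bigr)$, we get $m_{i+1}\le\min(1,m_i/2)+o(1)$. So $m_e\le2^{2-e}+o(1)$, and the result follows from Proposition \ref{generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix the restrictions of $\varphi$ to the primes of $\Sigma$. Let $\xi_\chi$ be characters of $(\Z/2^a)^\times$, not all trivial. We first show that
\begin{equation}\label{weyl}
\sum_\varphi\ \prod_{\chi\ne1}\xi_\chi\bigl(L(1-n,\chi\varphi)^\circ\bigr)=o(|\cM(X)|),
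\end{equation}
where the sum is over the generic $\varphi\in\cM(X)$ with these restrictions.

Let $\Xi$ be the set of $\chi$ with $\xi_\chi\ne1$. For $\chi\in\Xi$, let $2^{j_\chi+1}$ be the conductor of $\xi_\chi$. Then $j_\chi\ge1$ and $\xi_\chi(1+2^{j_\chi}t)=(-1)^t$. Fix $e\ge2$ and take $k_0=e+a$. By Proposition \ref{tight}, we may discard the $\varphi$ for which some $\varepsilon_\chi\ge e$, at a cost of $(2^{m+2-e}+o(1))|\cM(X)|$. Fix the values $\varepsilon_\chi<e$ for $\chi\in\Xi$, imposing no condition on the other characters, and put
\[
k=\max_{\chi\in\Xi}\,(\varepsilon_\chi+j_\chi+1).
\]
Since $k-1>\varepsilon_\chi$, the set of $\varphi$ with these values is a union of profiles of level $k$.

On one such profile, for $\chi\in\Xi$, the matrix $\tilde A_\chi=2^{\varepsilon_\chi}(R_\chi^0)^{-1}$ is fixed, integral and non-zero modulo $2$. We have
\[
\det R_\chi=\det R_\chi^0\cdot\det\bigl(1+2^{k-1-\varepsilon_\chi}\tilde A_\chi Y_\chi\bigr).
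\]
The value of $\xi_\chi$ on the second factor is $(-1)^{\tr(\tilde A_\chi Y_\chi)}$ if $\chi$ attains the maximum defining $k$, and is $1$ otherwise. Let $A_\chi$ be the reduction of $\tilde A_\chi$ for the $\chi\in\Xi$ attaining the maximum, and zero for all other $\chi$. This system is admissible.

The profile determines the odd parts, modulo $2^k$, of all the other factors in Theorem \ref{detformula}. So on this profile the summand in \eqref{weyl} is a constant times $(-1)^{\sum\tr(A_\chi\bar Y_\chi)}$. Apply Theorem \ref{cancel} and sum over the $\exp(O(\ell^2))$ profiles. Letting $X\to\infty$ and then $e\to\infty$ proves \eqref{weyl}. The profile also determines, modulo $2^k$, the odd parts of the Euler factors at the primes ramified in $E$. So \eqref{weyl} holds for $L^S$ as well.

Finally, the discriminant of $E$ is $\N\fd(\varphi)^{2^{m-1}}$ times a factor depending only on $F$ and the restrictions to $\Sigma$, of which there are finitely many. The $G$-extensions of discriminant at most $Y$ thus form a finite union of sets of the kind just considered, with $X\asymp Y^{2^{1-m}}$, apart from a proportion $o(1)$ that are not generic. Their total number is $\asymp|\cM(X)|$. Orthogonality of characters completes the proof.
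\end{proof}

\section{Applications}

We now take $n=2$. Densities refer to the ordering by discriminant, and $S$ is as in Theorem \ref{main}.

\begin{corollary}[Tame kernels and Fitting ideals]\label{tame}
Let $a\ge1$. As $E$ runs through the $G$-extensions of $F$, each of the following is equidistributed modulo $2^a$:
\begin{enumerate}
\item the tuple $\bigl(|K_2(\cO_{E_\chi})|^\circ\bigr)_{\chi\ne1}$, among all tuples of odd residues;
\item the tuple of odd parts of the components $k_2^S(E_\chi)^-$ of the Fitting ideal of $K_2(\cO_E^S)$, among all tuples of odd residues;
\item the number $|K_2(\cO_E)|^\circ$, among all odd residues.
\end{enumerate}
\end{corollary}

\begin{proof}
If $w_2(E)\ne w_2(F)$, then $E$ contains one of finitely many quadratic extensions of $F$ \cite[3.11, 3.12]{Sa}. For large $X$ this cannot happen when $\varphi$ is regular, since each $E_\chi$ then ramifies at a large prime. So $w_2(E)=w_2(E_\chi)=w_2(F)$ outside a set of density zero. The functional equation shows that $L(-1,\chi\varphi)$ has sign $(-1)^{[F:\Q]}$. Parts (1) and (3) now follow from Proposition \ref{known}, Theorem \ref{main} and the factorization of the zeta-functions.

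For (2) we need $|L^S(-1,\chi\varphi)|$ in place of $L^S(-1,\chi\varphi)$. The sign of each removed Euler factor is determined by the profile, so the proof of \eqref{weyl} applies to the absolute values too.
\end{proof}

Away from $2$, the tame kernel of $E$ is the direct sum of $K_2(\cO_F)\otimes\Z[\frac12]$ and the groups
\[
M_\chi=e_\chi\bigl(K_2(\cO_E)\otimes\Z[\tfrac12]\bigr),\qquad\chi\ne1 .
\]
The order of $M_\chi$ is $|K_2(\cO_{E_\chi})|^\circ/|K_2(\cO_F)|^\circ$. Although our method does not control any single odd prime, it does give information on the structure of these groups.

\begin{corollary}[Odd torsion in the tame kernel]
Among the $G$-extensions of any totally real field $F$:
\begin{enumerate}
\item with lower density at least $1-2^{1-2^m}$, some $M_\chi$ has an element whose order is a prime congruent to $3$ modulo $4$;
\item with lower density at least $2^{1-2^m}$, every $M_\chi$ has such an element;
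\item with upper density at most $4^{1-2^m}$, every $M_\chi$ has square order.
\end{enumerate}
\end{corollary}

\begin{proof}
By Corollary \ref{tame}(1), the $2^m-1$ orders $|M_\chi|$ are independent and equidistributed among the odd residues modulo $8$. An integer congruent to $3$ modulo $4$ has a prime factor of that form, and an odd square is $1$ modulo $8$.
\end{proof}

\end{document}
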